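\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath,cite}

\newcommand{\ip}[2]{\left\langle #1 , #2 \right\rangle}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eu}{{\mathrm e}}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spa}{sp}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}

\title{A data-independent volume measure and linear-size sparsifiers for convex cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Suppose a convex cone has a logarithmically homogeneous self-concordant barrier with parameter $\nu$. We show that every sum of elements of the cone is approximated, within a factor $1\pm\epsilon$ in the order of the cone, by a non-negative combination of $O(\nu/\epsilon^2)$ of its terms. This order is optimal. It was known for the positive semidefinite cone and for barriers with an additional property, while the bound for general cones was $O(\nu^2/\epsilon^2)$. The proof rests on a {\em volume measure} of the cone, which determines the best bound proportional to $1/\epsilon^2$ up to an absolute factor and which we estimate through the {\em norms induced} by interior points. The same estimate sparsifies any Minkowski sum in $\R^n$ to $O(n/\epsilon^2)$ terms, up to translation.
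\end{abstract}

\section{Introduction}

This paper concerns the number of terms needed to approximate a sum of elements of a convex cone. We determine its worst-case order in terms of the accuracy and the barrier parameter of the cone.

Let $x_1,\dots,x_m$ belong to a closed convex cone $K$, and suppose their sum $e$ is an interior point of $K$. An {\em $\epsilon$-sparsifier} of the sum is a vector of weights $\lambda\in\R^m_+$ such that
\begin{equation}\label{eq.sparsifier}
(1-\epsilon)e\preceq\sum_{i=1}^m\lambda_ix_i\preceq(1+\epsilon)e,
\end{equation}
where $x\preceq y$ means $y-x\in K$. Its {\em size} is the number of non-zero weights. The notion comes from the work of Bencz\'ur and Karger~\cite{BencK96} and of Spielman and Teng~\cite{SpieT11} on graphs. For the cone of $n\times n$ positive semidefinite matrices, Batson, Spielman, and Srivastava~\cite{BatsSS12} proved that size $O(n/\epsilon^2)$ suffices; see~\cite{SilvHS16} for summands of arbitrary rank. The dimension of this cone is quadratic in $n$, whereas its optimal barrier parameter in the sense of Nesterov and Nemirovskii~\cite{NestN94} is $n$.

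Saunderson~\cite{Saun25} formulated the problem for general cones and related it to the barrier parameter. He showed that a $\nu$-logarithmically homogeneous self-concordant barrier yields sparsifiers of size $\lceil(4\nu/\epsilon)^2\rceil$. He obtained the linear bound $\lceil4\nu/\epsilon^2\rceil$ when the barrier is also {\em pairwise self-concordant}, as the standard barriers of hyperbolicity cones are. This leaves open whether the dependence on $\nu$ is linear for every cone. The difference matters even in the semidefinite case, where the quadratic bound is weaker than Carath\'eodory's theorem. We prove that size $O(\nu/\epsilon^2)$ suffices with no additional assumption on the barrier.

We use induced norms, as in the approach of Pe\~na and Roshchina~\cite{PenaR20} to the conditioning of conic systems. They replace a data-dependent quantity with a geometric one and leave the choice of norm free. They then exploit the norm induced by the cone and an interior point, whose dual norm is linear on the dual cone, and they relate the resulting measures to the symmetry of the cone. Our argument for sparsification has similar ingredients. The error in~\eqref{eq.sparsifier} is measured in the norm induced by $e$. We replace the size of the best sparsifier with a volume measure of certain images of the dual cone. The unit ball of the norm induced by a point of such an image is, up to translation, the largest part of the image that is symmetric about the point. The linearity of the dual norm lets us bound the volume of each such ball. Integrating over the inducing point then bounds the volume measure.

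The argument needs little from the barrier $F$, namely that $\exp(-F)$ is homogeneous, vanishes at the boundary, and is convex along the directions of the summands. The volume of a convex body has analogous properties under Minkowski addition, and so we also obtain sparsifiers of size $O(n/\epsilon^2)$ for sums of seminorms on $\R^n$. For sums of absolute values of linear forms, that problem was studied by Bourgain, Lindenstrauss, and Milman~\cite{BourLM89} and by Talagrand~\cite{Tala90}, who obtained size $O(n\log(n)/\epsilon^2)$. Reis and Rothvoss~\cite{ReisR26} recently obtained $O(n\log(1/\epsilon)/\epsilon^2)$. For general seminorms, Jambulapati, Lee, Liu, and Sidford~\cite{JambLLS23} obtained $O(n\log(n/\epsilon)\log^{2.5}(n)/\epsilon^2)$. Our bound is smaller than these, but the subject is moving quickly and we make no claim of priority for this application.

Several of our tools are borrowed. Sparsification by repeated partial coloring is due to Reis and Rothvoss~\cite{ReisR20}, and finding a partial coloring with a random linear objective is due to Eldan and Singh~\cite{EldaS18}. The closest precedent we know for applying Jensen's inequality to a coordinatewise convex volume, and then symmetrizing, is~\cite{ReisR26}. The integration over centers of symmetry is a form of Stein's averaging argument~\cite{Stei56}.

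The paper proceeds as follows. Section~\ref{sec.measure} defines the volume measure. Section~\ref{sec.sparse} shows that it is equivalent to the best constant in a sparsification bound proportional to $1/\epsilon^2$ (Theorem~\ref{thm.equiv}). Section~\ref{sec.induced} estimates it by means of induced norms (Theorem~\ref{thm.volume}). Section~\ref{sec.barrier} deduces our main result (Theorem~\ref{thm.barrier}) and shows that its order is optimal. Section~\ref{sec.minkowski} treats Minkowski sums.

\section{Data-independent volume measure}
\label{sec.measure}

Let $E$ be a finite dimensional real inner product space. Throughout, $K\ne E$ is a closed convex cone in $E$ with non-empty interior, and
\[
K^*:=\{u\in E:\ip{u}{x}\ge0\ \text{ for all }x\in K\}.
\]
We allow $K$ to contain lines, and call it {\em regular} if it contains none. We write $\one$ for the vector of ones and $\eu$ for the base of the natural logarithm. For a set $I$ of indices, $P_I$ is the projection onto the coordinate subspace $\R^I$. Volumes of subsets of $\R^I$ are taken in dimension $|I|$.

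Each $e\in\interior(K)$ {\em induces} the seminorm
\[
\|x\|_e:=\min\{\alpha\ge0:-\alpha e\preceq x\preceq\alpha e\},
\]
which is a norm when $K$ is regular~\cite{CheuCP08,PenaR20}. In that case its dual norm satisfies
\begin{equation}\label{eq.linear}
\|u\|_e^*=\ip{u}{e}\quad\text{for all }u\in K^*.
\end{equation}
Indeed, $\|x\|_e\le1$ implies $\ip{u}{e-x}\ge0$, with equality at $x=e$. Condition~\eqref{eq.sparsifier} says that $\|\sum_i\lambda_ix_i-e\|_e\le\epsilon$.

It will be useful to restrict the summands. Fix a convex cone $\A\subseteq K$ that meets $\interior(K)$. For $\epsilon\in(0,1)$, the {\em sparsification number} $\spa_{K,\A}(\epsilon)$ is the least integer $N$ with the following property: every finite list of elements of $\A$ whose sum lies in $\interior(K)$ has an $\epsilon$-sparsifier of size at most $N$. Since $\|e\|_e=1$, this number is at least one. By Carath\'eodory's theorem it is at most $\dim(E)$. We write $\spa_K$ when $\A=K$. Apart from the convention at its jumps, $\spa_K$ is the sparsification function of~\cite{Saun25}.

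For a list $X=(x_1,\dots,x_k)$ of elements of $K$, consider the convex cone
\[
D(X):=\{(\ip{u}{x_1},\dots,\ip{u}{x_k}):u\in K^*\}\subseteq\R^k_+.
\]
Let $\Delta_k:=\{t\in\R^k_+:\ip{\one}{t}\le1\}$. The fraction of this simplex occupied by $D(X)$ is
\begin{equation}\label{eq.omega}
\omega(X):=k!\,\vol(D(X)\cap\Delta_k)=\int_{D(X)}\exp(-\ip{\one}{t})\,dt.
\end{equation}
The two expressions agree because the integral equals $\int_0^\infty\exp(-r)\vol(D(X)\cap r\Delta_k)\,dr$. Define the {\em volume measure}
\begin{equation}\label{eq.mu}
\mu(K,\A):=\sup\left\{k\,\omega(x_1,\dots,x_k)^{2/k}:\ k\ge1,\ x_1,\dots,x_k\in\A\cap\interior(K)\right\}.
\end{equation}
It depends only on the two cones and is unchanged by linear isomorphisms. We have $\omega\le1$, with equality for $k=1$, and $\omega=0$ for $k>\dim(E)$. Hence $1\le\mu(K,\A)\le\dim(E)$.

The next proposition connects $D(X)$ with the error of a sparsifier. We write $X_I$ for the sublist of $X$ indexed by $I$.

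\begin{proposition}\label{prop.dual}
Let $X=(x_1,\dots,x_m)$ be a list in $K$ with sum $e\in\interior(K)$. Put $T:=D(X)\cap\Delta_m$ and $B:=\conv(T\cup-T)$. Then $T$ is a compact convex set containing $0$, and
\[
\Big\|\sum_{i=1}^mz_ix_i\Big\|_e=\max_{b\in B}\ip{b}{z}\quad\text{for all }z\in\R^m.
\]
Moreover, $\vol(P_IT)\le\omega(X_I)/|I|!$ for every non-empty set $I$ of indices.
\end{proposition}
\begin{proof}
The set $T$ is the image of $\{u\in K^*:\ip{u}{e}\le1\}$ under $u\mapsto(\ip{u}{x_i})_i$. The latter set is compact because $e\in\interior(K)$. Since $K^{**}=K$, the relation $-\alpha e\preceq x\preceq\alpha e$ holds exactly when $|\ip{u}{x}|\le\alpha\ip{u}{e}$ for all $u\in K^*$. This gives the formula for the seminorm. The last assertion follows from $P_IT\subseteq D(X_I)\cap\Delta_{|I|}$.
\end{proof}

\section{Sparsification number}
\label{sec.sparse}

We now compare the volume measure with the sparsification number. Besides the Brunn--Minkowski inequality, we use two classical results. The inequality of Rogers and Shephard~\cite{RogeS58} states that a compact convex set $T\subseteq\R^k$ containing $0$ satisfies
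\begin{equation}\label{eq.rs}
\vol(\conv(T\cup-T))\le2^k\vol(T).
\end{equation}
The Blaschke--Santal\'o inequality~\cite{Schn14} states that, among origin-symmetric convex bodies $Q\subseteq\R^r$, the product of the volumes of $Q$ and its polar $Q^\circ$ is largest for the Euclidean ball. In particular,
\begin{equation}\label{eq.santalo}
\vol(Q)\vol(Q^\circ)\le(2\pi\eu/r)^r.
\end{equation}

The following step removes a quarter of the terms of a sum.

\begin{proposition}\label{prop.step}
Let $x_1,\dots,x_m\in\A$ have sum $e\in\interior(K)$, and let $\mu:=\mu(K,\A)$. There exists $z\in[-1,1]^m$ with more than $m/4$ entries equal to $-1$ such that
\[
\Big\|\sum_{i=1}^mz_ix_i\Big\|_e\le31\sqrt{\mu/m}.
\]
\end{proposition}
\begin{proof}
We may assume that every $x_i$ lies in $\interior(K)$. Otherwise apply this case to the terms $x_i+\delta e$ and let $\delta\downarrow0$, using that the admissible vectors $z$ form a compact set.

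Put $\eta:=31\sqrt{\mu/m}$ and $k:=\lceil m/2\rceil$, and let $T$ and $B$ be as in Proposition~\ref{prop.dual}. For $g\in[-1,1]^m$, let $z$ be a solution of
\begin{equation}\label{eq.program}
\max\Big\{\ip{g}{z}:\ z\in[-1,1]^m,\ \max_{b\in B}\ip{b}{z}\le\eta\Big\}.
\end{equation}
The origin is strictly feasible, so the optimality conditions give $g=\tau b+y$, where $\tau\ge0$, $b\in B$, $\tau\ip{b}{z}=\tau\eta$, and $y$ is in the normal cone of the cube at $z$. Thus $\ip{y}{z}\ge0$, and $y_i=0$ whenever $|z_i|<1$. The first property gives $\tau\eta\le\ip{g}{z}\le m$. Consequently, if $|z_i|<1$ for all $i\in I$, then
\begin{equation}\label{eq.cylinder}
P_Ig\in\frac m\eta\,P_IB.
\end{equation}

Now let $g$ be uniformly distributed in the cube, and fix $I$ with $|I|=k$. By~\eqref{eq.rs}, Proposition~\ref{prop.dual}, and~\eqref{eq.mu},
\[
\vol(P_IB)\le2^k\vol(P_IT)\le\frac{2^k(\mu/k)^{k/2}}{k!}.
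\]
Since $k!\ge(k/\eu)^k$ and $k\ge m/2$, the probability of~\eqref{eq.cylinder} is at most
\[
2^{-k}\Big(\frac m\eta\Big)^k\vol(P_IB)\le\Big(\frac{2\eu\sqrt{2\mu/m}}{\eta}\Big)^k=\Big(\frac{2\sqrt2\,\eu}{31}\Big)^k<4^{-k}.
\]
There are at most $2^m\le4^k$ such sets $I$. Hence for some $g$ none of them satisfies~\eqref{eq.cylinder}. The corresponding $z$ has at most $k-1<m/2$ entries in $(-1,1)$. By Proposition~\ref{prop.dual}, either $z$ or $-z$ has the required properties.
\end{proof}

Repeating this step gives the upper bound in the next theorem. The lower bound shows that passing to volumes loses only an absolute factor.

\begin{theorem}\label{thm.equiv}
With $c:=500^2$,
\[
\frac{\mu(K,\A)}{c}\le\sup_{0<\epsilon<1}\epsilon^2\spa_{K,\A}(\epsilon)\le c\,\mu(K,\A).
\]
\end{theorem}
\begin{proof}
Write $\mu:=\mu(K,\A)$. We begin with the upper bound. Fix $\epsilon\in(0,1)$ and put $N:=c\mu/\epsilon^2$. Start from a sum $e_0\in\interior(K)$ of elements of $\A$. As long as the current sum $e_j$ has $m_j>N$ terms, apply Proposition~\ref{prop.step}, multiply the $i$th term by $1+z_i$, and discard the terms with $z_i=-1$. The new sum $e_{j+1}$ has $m_{j+1}\le3m_j/4$ terms, all in $\A$, and
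\[
(1-\eta_j)e_j\preceq e_{j+1}\preceq(1+\eta_j)e_j,\qquad\eta_j:=31\sqrt{\mu/m_j}<1.
\]
In particular $e_{j+1}\in\interior(K)$, so the procedure can continue. It ends with at most $N$ terms. Summing backwards from the last step,
\[
\sum_j\eta_j\le\frac{31\sqrt{\mu/N}}{1-\sqrt{3/4}}\le\frac\epsilon2.
\]
Thus $\prod_j(1-\eta_j)\ge1-\epsilon$ and $\prod_j(1+\eta_j)\le\exp(\epsilon/2)\le1+\epsilon$. The accumulated weights therefore form an $\epsilon$-sparsifier.

For the lower bound, denote the supremum in the statement by $a$, so that $1\le a<\infty$. We show by induction on $k$ that every list $X=(x_1,\dots,x_k)$ in $\A\cap\interior(K)$ satisfies
\begin{equation}\label{eq.induction}
\omega(X)^{1/k}\le411\sqrt{a/k}.
\end{equation}
Put $j:=\lfloor k/2\rfloor$ and $r:=k-j$. If $j\le a$, then $k\le3a$ and~\eqref{eq.induction} follows from $\omega(X)\le1$. We may thus assume $j>a$, and also $\omega(X)>0$. Put $\epsilon:=\sqrt{a/j}<1$, so that $\spa_{K,\A}(\epsilon)\le j$. Let $e$, $T$, and $B$ be as in Proposition~\ref{prop.dual}. Then $B$ is an origin-symmetric convex body and $B^\circ=\{z:\|\sum_iz_ix_i\|_e\le1\}$.

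For $w\in(0,1]^k$ the sum $\sum_iw_ix_i$ lies in $\interior(K)$ and is $\preceq e$. Sparsifying it gives a vector $\lambda$ with at most $j$ non-zero entries and $w-\lambda\in\epsilon B^\circ$. Hence $P_Jw\in\epsilon P_JB^\circ$ for some set $J$ of $r$ indices. There are at most $2^k\le4^r$ such sets, and the cube $(0,1]^k$ has volume one. It follows that one of them satisfies $\vol(P_JB^\circ)\ge(4\epsilon)^{-r}$. The polar of $P_JB^\circ$ in $\R^J$ is $B\cap\R^J$, so~\eqref{eq.santalo} yields
\[
\vol(B\cap\R^J)\le(8\pi\eu\,\epsilon/r)^r.
\]
If $S$ is a non-empty section of $T$ parallel to $\R^J$, then $(S-S)/2\subseteq B\cap\R^J$. By the Brunn--Minkowski inequality, the $r$-dimensional volume of $S$ obeys the same bound. Let $I$ be the complement of $J$. Fubini's theorem, Proposition~\ref{prop.dual}, and the inequality $k!/j!\le(2r)^r$ give
\[
\omega(X)=k!\vol(T)\le k!\Big(\frac{8\pi\eu\,\epsilon}{r}\Big)^r\frac{\omega(X_I)}{j!}\le(137\epsilon)^r(411\epsilon)^j,
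\]
where the last step also uses the induction hypothesis. Since $k/3\le j\le k/2$, we conclude that
\[
\omega(X)^{1/k}\le\sqrt{137\cdot411}\,\sqrt{3a/k}=411\sqrt{a/k}.
\]
This proves~\eqref{eq.induction}, and therefore $\mu\le411^2a\le ca$.
\end{proof}

\section{Induced norms and volume functions}
\label{sec.induced}

We turn to a sufficient condition for the volume measure to be small. A {\em volume function of degree $\nu>0$} for $(K,\A)$ is a function $V:E\to[0,\infty)$ with the following properties.
\begin{description}
\item[(V1)] $V(tx)=t^\nu V(x)$ for all $x\in E$ and $t>0$.
\item[(V2)] $V$ is positive on $\interior(K)$ and zero outside $K$.
\item[(V3)] For all $y\in E$ and $x\in\A$, the function $t\mapsto V(y+tx)$ is convex on $\R$.
\end{description}
The model is the determinant on the positive semidefinite cone, extended by zero.

Let $X$ be a list of $k$ elements of $\A\cap\interior(K)$ with $\omega(X)>0$. Then $D:=D(X)$ has non-empty interior and lies in $\R^k_+$, and it is closed by Proposition~\ref{prop.dual}. Thus $D$ is a regular cone. For $s\in\interior(D)$, let $\|\cdot\|_s$ be the norm on $\R^k$ induced by $D$ and $s$. Its unit ball is
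\[
U_s:=\{h\in\R^k:s+h\in D,\ s-h\in D\}.
\]
The entries of $s$ are positive. For $\sigma\in\{-1,1\}^k$ put
\[
z_\sigma:=(\sigma_1/s_1,\dots,\sigma_k/s_k).
\]
Since $\R^k_+\subseteq D^*$, identity~\eqref{eq.linear} shows that $z_\sigma$ is a signed sum of $k$ vectors of dual norm one. A volume function forces cancellation in this sum, for every choice of $s$.

We use the bounded differences inequality in its exponential form~\cite[Section~6.1]{BoucLM13}. If $\sigma$ is uniform on $\{-1,1\}^k$ and changing one sign changes $f(\sigma)$ by at most $2$, then
\begin{equation}\label{eq.bounded}
\Ex\exp(\delta f)\le\exp(\delta\,\Ex f+\delta^2k/2)\quad\text{for all }\delta>0.
\end{equation}

\begin{proposition}\label{prop.signs}
Suppose $(K,\A)$ has a volume function of degree $\nu$. Then for $X$ as above and every $s\in\interior(D)$,
\[
\Ex\|z_\sigma\|_s^*\le5\sqrt{\nu k}.
\]
\end{proposition}
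\begin{proof}
Let $V$ be the volume function and put $W(p):=V(\sum_ip_ix_i)$ for $p\in\R^k$. By (V2), $W(p)>0$ implies $\sum_ip_ix_i\in K$, and hence $p\in D^*$. By (V3), $W$ is convex in each coordinate separately. In particular, it is bounded on every box by its largest value at a vertex. The slice $\{p\in D^*:\ip{s}{p}=1\}$ is compact, so
\[
M:=\sup\{W(p):p\in D^*,\ \ip{s}{p}=1\}
\]
is finite. It is positive because $V(x_1)>0$. By (V1), $W(p)\le M\ip{s}{p}^\nu$ for all $p\in D^*$.

Put $\delta:=\sqrt{\nu/k}$ and
\[
f(\sigma):=\tfrac34\ip{s}{z_\sigma}-\tfrac14\|z_\sigma\|_s^*.
\]
We claim that for every $q\in D^*$ with $\ip{s}{q}=\nu$ and every $\sigma$,
\begin{equation}\label{eq.pointwise}
W(q+\delta z_\sigma)\le M(2\nu)^\nu\exp(\delta f(\sigma)).
\end{equation}
To see this, let $p:=q+\delta z_\sigma$ and $r:=\ip{s}{p}=\nu+\delta\ip{s}{z_\sigma}$. We may assume $W(p)>0$, so that $p\in D^*$. Applying~\eqref{eq.linear} to both $p$ and $q$ gives
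\[
\delta\|z_\sigma\|_s^*\le\|p\|_s^*+\|q\|_s^*=r+\nu=2r-\delta\ip{s}{z_\sigma}.
\]
Therefore
\[
\frac r2-\nu=\delta\ip{s}{z_\sigma}-\frac r2\le\delta f(\sigma).
\]
The inequality $y\le\exp(y-1)$ at $y=r/(2\nu)$ gives $r^\nu\le(2\nu)^\nu\exp(r/2-\nu)$. Since $W(p)\le Mr^\nu$, the claim follows.

Jensen's inequality, applied to one coordinate at a time, gives $W(q)\le\Ex W(q+\delta z_\sigma)$. The supremum of $W(q)$ over the admissible $q$ is $M\nu^\nu$. Thus~\eqref{eq.pointwise} implies
\[
1\le2^\nu\,\Ex\exp(\delta f).
\]
Changing one sign changes each of $\ip{s}{z_\sigma}=\sum_i\sigma_i$ and $\|z_\sigma\|_s^*$ by at most $2$, so~\eqref{eq.bounded} applies to $f$. As $\Ex f=-\frac14\Ex\|z_\sigma\|_s^*$, we obtain
\[
\Ex\|z_\sigma\|_s^*\le\frac4\delta\Big(\nu\log2+\frac{\delta^2k}{2}\Big)=(4\log2+2)\sqrt{\nu k}\le5\sqrt{\nu k}.\qedhere
\]
\end{proof}

Proposition~\ref{prop.signs} concerns one induced norm at a time. We now integrate over all of them.

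\begin{theorem}\label{thm.volume}
If $(K,\A)$ has a volume function of degree $\nu$, then $\mu(K,\A)\le400\nu$. Consequently,
\[
\spa_{K,\A}(\epsilon)\le\frac{10^8\,\nu}{\epsilon^2}\quad\text{for all }\epsilon\in(0,1).
\]
\end{theorem}
\begin{proof}
Let $X$ be a list of $k$ elements of $\A\cap\interior(K)$ with $\omega:=\omega(X)>0$, and let $D:=D(X)$. Fix $s\in\interior(D)$ and put $w:=\Ex\|z_\sigma\|_s^*$.

We first bound the volume of $U_s$ in terms of $w$; estimates of this kind are standard, see~\cite{CarlP88}. The set
\[
Q:=\{(h_1/s_1,\dots,h_k/s_k):h\in U_s\}
\]
satisfies $\max_{y\in Q}\ip{\sigma}{y}=\|z_\sigma\|_s^*$. Let $\bar Q$ be the Minkowski average of the $2^k$ images of $Q$ under sign changes of the coordinates. Then $\max_{y\in\bar Q}\ip{\sigma}{y}=w$ for every $\sigma\in\{-1,1\}^k$, so $\bar Q$ lies in the $\ell_1$-ball of radius $w$. By the Brunn--Minkowski inequality,
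\[
\vol(Q)\le\vol(\bar Q)\le(2w)^k/k!.
\]
Since $D\cap(s-D)=(s+U_s)/2$, Proposition~\ref{prop.signs} yields
\[
\vol(D\cap(s-D))\le\frac{w^k}{k!}\prod_{i=1}^ks_i
\le\Big(5\sqrt{\nu/k}\Big)^k\prod_{i=1}^k(\eu s_i)
\le\Big(10\sqrt{\nu/k}\Big)^k\exp(\ip{\one}{s}/2).
\]
The last step uses $\eu s_i\le2\exp(s_i/2)$.

Next, square the integral in~\eqref{eq.omega} and let $s$ be the sum of the two variables of integration. The boundary of $D$ has measure zero, so
\begin{align*}
\omega^2&=\int_D\exp(-\ip{\one}{s})\vol(D\cap(s-D))\,ds\\
&\le\Big(10\sqrt{\nu/k}\Big)^k\int_D\exp(-\ip{\one}{s}/2)\,ds=\Big(20\sqrt{\nu/k}\Big)^k\omega.
\end{align*}
Hence $k\,\omega^{2/k}\le400\nu$. The bound on $\spa_{K,\A}$ follows from Theorem~\ref{thm.equiv}.
\end{proof}

\section{Self-concordant barriers}
\label{sec.barrier}

In this section $K$ is regular. A {\em $\nu$-logarithmically homogeneous self-concordant barrier} for $K$ is a convex $C^3$ function $F:\interior(K)\to\R$ that tends to $+\infty$ at the boundary of $K$ and satisfies
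\[
F(tp)=F(p)-\nu\log t,\qquad|F'''(p)[h,h,h]|\le2\,(F''(p)[h,h])^{3/2}
\]
for all $p\in\interior(K)$, $t>0$, and $h\in E$. We use one standard consequence of this definition~\cite[Theorem~5.1.14]{Nest18}:
\begin{equation}\label{eq.recession}
(F''(p)[x,x])^{1/2}\le-F'(p)[x]\quad\text{for all }p\in\interior(K),\ x\in K.
\end{equation}

Our main result replaces the quadratic dependence on $\nu$ in~\cite{Saun25} with a linear one. Up to the value of the constant, it contains the theorem of~\cite{BatsSS12} and the bound of~\cite{Saun25} for pairwise self-concordant barriers.

\begin{theorem}\label{thm.barrier}
Let $K$ be a regular cone with a $\nu$-logarithmically homogeneous self-concordant barrier. Then
\[
\spa_K(\epsilon)\le\frac{10^8\,\nu}{\epsilon^2}\quad\text{for all }\epsilon\in(0,1).
\]
\end{theorem}
\begin{proof}
Let $F$ be the barrier. Put $V:=\exp(-F)$ on $\interior(K)$ and $V:=0$ elsewhere. Then $V$ is continuous and satisfies (V1) and (V2). By Theorem~\ref{thm.volume}, it suffices to check (V3) with $\A=K$.

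Let $y\in E$, $x\in K\setminus\{0\}$, and $\phi(t):=V(y+tx)$. If the line $y+\R x$ misses $\interior(K)$, then $\phi=0$. Otherwise $p:=y+tx$ lies in $\interior(K)$ exactly for $t$ in a half-line $(t_0,\infty)$. There~\eqref{eq.recession} gives
\[
\phi''(t)=\phi(t)\left((F'(p)[x])^2-F''(p)[x,x]\right)\ge0.
\]
Thus $\phi$ is convex and non-negative on $[t_0,\infty)$, and it vanishes on $(-\infty,t_0]$. Such a function is convex on $\R$.
\end{proof}

The proof also gives a lower bound on barrier parameters: every such barrier for $K$ has $\nu\ge\mu(K,K)/400$. Products of second-order cones show that the order $\nu/\epsilon^2$ in Theorem~\ref{thm.barrier} cannot be improved.

\begin{example}\label{ex.tight}
Let $\epsilon\in(0,1/2]$ and $n\ge4/\epsilon^2$. Let $K$ be the product of $r$ copies of $\{(\tau,y)\in\R\times\R^n:\|y\|_2\le\tau\}$. The sum of the barriers $-\log(\tau^2-\|y\|_2^2)$ has parameter $\nu=2r$. In each factor take the $n$ summands $(1,b_i)$, where $b_1,\dots,b_n$ is the standard basis of $\R^n$. Their sum is the interior point $(n,\one)$.

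Let $\lambda\in\R^n_+$ be the weights that an $\epsilon$-sparsifier assigns to one factor. The two inequalities in~\eqref{eq.sparsifier} imply
\[
\|\lambda\|_1\ge(1-\epsilon)n\ge n/2,\qquad\|\lambda-(1+\epsilon)\one\|_2\le(1+\epsilon)n-\|\lambda\|_1\le2\epsilon n.
\]
Hence $\|\lambda\|_2\le2\epsilon n+2\sqrt n\le3\epsilon n$, and $\lambda$ has at least $\|\lambda\|_1^2/\|\lambda\|_2^2\ge1/(36\epsilon^2)$ non-zero entries. Adding over the factors,
\[
\spa_K(\epsilon)\ge\frac{\nu}{72\epsilon^2}.
\]
\end{example}

Theorem~\ref{thm.barrier} also applies to sums on the boundary of $K$, by the next proposition. Monotonicity along faces is proved in~\cite{Saun25} under additional exposedness assumptions. A limiting argument removes them.

\begin{proposition}\label{prop.faces}
Let $G\ne\{0\}$ be a face of a regular cone $K$, regarded as a cone in its linear span. Then $\spa_G(\epsilon)\le\spa_K(\epsilon)$ for all $\epsilon\in(0,1)$.
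\end{proposition}
\begin{proof}
Assume $G\ne K$. Let $x_1,\dots,x_m\in G\setminus\{0\}$ have sum $e$, and fix $x_0\in\interior(K)$. For $\delta\in(0,1)$, sparsifying the list $\delta x_0,x_1,\dots,x_m$ gives a non-negative combination of $x_0,\dots,x_m$ that has at most $\spa_K(\epsilon)$ non-zero coefficients and lies between $(1-\epsilon)(e+\delta x_0)$ and $(1+\epsilon)(e+\delta x_0)$. Pairing with a point of $\interior(K^*)$ shows that the coefficients are bounded independently of $\delta$.

Passing to a subsequential limit as $\delta\downarrow0$, we get a combination $y=\sum_{i=0}^m\lambda_ix_i$ with the same bound on its size and $(1-\epsilon)e\preceq y\preceq(1+\epsilon)e$. The elements $(1+\epsilon)e-y$ and $y-(1-\epsilon)e$ of $K$ add up to $2\epsilon e\in G$, so both lie in $G$. It follows that $y\in G$, and then that $\lambda_0x_0\in G$. Hence $\lambda_0=0$, and $(\lambda_1,\dots,\lambda_m)$ is an $\epsilon$-sparsifier with respect to $G$.
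\end{proof}

\section{Minkowski sums}
\label{sec.minkowski}

We finally apply Theorem~\ref{thm.volume} with a cone of summands that is smaller than $K$. Write $h_C(\xi):=\max_{y\in C}\ip{y}{\xi}$ for the support function of a non-empty compact convex set $C\subseteq\R^n$.

We rely on two facts from~\cite{Schn14}. The first is Aleksandrov's lemma~\cite[Lemma~7.5.3]{Schn14}. Let $f$ and $\psi$ be continuous functions on the unit sphere with $f>0$, and let
\[
Z_t:=\{y\in\R^n:\ip{y}{\xi}\le f(\xi)+t\psi(\xi)\ \text{ for all unit vectors }\xi\}.
\]
Then the derivative of $\vol(Z_t)$ at $t=0$ is $\int\psi\,dS_{Z_0}$, where $S_Z$ is the surface area measure of a convex body $Z$. The second fact is that $\int h_C\,dS_Z$, being $n$ times a mixed volume, is monotone in $Z$ under inclusion. Together they give the convexity of the volume of an eroded body, a property that goes back to Matheron~\cite{Math78}.

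\begin{corollary}\label{corol.minkowski}
Let $C_1,\dots,C_m\subseteq\R^n$ be non-empty compact convex sets with Minkowski sum $C$, and let $\epsilon\in(0,1)$. There exist $\lambda\in\R^m_+$ with at most $10^8n/\epsilon^2$ non-zero entries and $y,y'\in\R^n$ such that
\[
(1-\epsilon)C+y\subseteq\sum_{i=1}^m\lambda_iC_i\subseteq(1+\epsilon)C+y'.
\]
If every $C_i$ is origin-symmetric, one can take $y=y'=0$.
\end{corollary}
\begin{proof}
Translate the sets so that each contains $0$, and restrict to the span of $C$. The case $C=\{0\}$ is trivial, so we may assume $n\ge1$ and $\interior(C)\ne\emptyset$. For $w\in E:=\R^m$ define
\[
Z(w):=\Big\{y\in\R^n:\ip{y}{\xi}\le\sum_{i=1}^mw_ih_{C_i}(\xi)\ \text{ for all }\xi\in\R^n\Big\},\qquad V(w):=\vol(Z(w)).
\]
Let $K:=\{w:Z(w)\ne\emptyset\}$ and $\A:=\R^m_+$. The map $Z$ is positively homogeneous and locally bounded, has closed graph, and satisfies $Z(w)+Z(w')\subseteq Z(w+w')$. Hence $K$ is a closed convex cone. It contains $\A$ but not $-\one$.

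We check that $V$ is a volume function of degree $n$. Property (V1) is clear. If $w\in\interior(K)$, then $w-\delta\one\in K$ for some $\delta>0$, so $Z(w)$ contains a translate of $\delta C$. This gives (V2).

For (V3), fix $w\in E$ and $a\in\A$, and put $A:=\sum_ia_iC_i$ and $Z_t:=Z(w+ta)$. Since $0\in A$, the sets $Z_t$ increase with $t$. The set of $t$ for which $Z_t$ has non-empty interior is open, so it is empty, all of $\R$, or a half-line $(t_0,\infty)$. At any such $t$, Aleksandrov's lemma, applied after moving an interior point of $Z_t$ to the origin, gives
\[
\frac{d}{dt}\vol(Z_t)=\int h_A\,dS_{Z_t}.
\]
This derivative is non-negative and non-decreasing in $t$. In the case of a half-line, $Z_{t_0}=\bigcap_{t>t_0}Z_t$ has empty interior, so $\vol(Z_t)\to0$ as $t\downarrow t_0$. In all three cases $\vol(Z_t)$ is convex on $\R$.

Apply Theorem~\ref{thm.volume} to the standard basis vectors of $\R^m$, whose sum is $\one\in\interior(K)$. We obtain $\lambda$ of the stated size such that $Z(\lambda-(1-\epsilon)\one)$ contains a point $y$ and $Z((1+\epsilon)\one-\lambda)$ contains a point $-y'$. These are the two inclusions, expressed through support functions. In the symmetric case the inclusions also hold with $-y$ and $-y'$, and averaging removes the translations.
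\end{proof}

Seminorms are the support functions of origin-symmetric compact convex sets. Thus any seminorms $N_1,\dots,N_m$ on $\R^n$ admit non-negative weights, $O(n/\epsilon^2)$ of them non-zero, such that
\[
(1-\epsilon)\sum_{i=1}^mN_i(\xi)\le\sum_{i=1}^m\lambda_iN_i(\xi)\le(1+\epsilon)\sum_{i=1}^mN_i(\xi)\quad\text{for all }\xi\in\R^n.
\]
The choice $N_i(\xi)=|\ip{a_i}{\xi}|$ embeds every $n$-dimensional subspace of $\ell_1^m$ into $\ell_1^{O(n/\epsilon^2)}$ with distortion $(1+\epsilon)/(1-\epsilon)$. The choice $N_i(\xi)=\max_{j,l\in H_i}|\xi_j-\xi_l|$ gives cut sparsifiers with $O(n/\epsilon^2)$ edges for a hypergraph with $n$ vertices and edges $H_1,\dots,H_m$.

\section{Conclusion}

We have related the sparsification of conic sums to the volume measure $\mu(K,\A)$, which records how much of a simplex an image of the dual cone can occupy. For a regular cone with a $\nu$-logarithmically homogeneous self-concordant barrier, our results read
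\[
\sup_{0<\epsilon<1}\epsilon^2\spa_K(\epsilon)\asymp\mu(K,K)\le400\nu,
\]
where $\asymp$ denotes equality up to absolute factors. Together with Example~\ref{ex.tight}, this shows that the worst-case size of an $\epsilon$-sparsifier over all such cones is of order $\nu/\epsilon^2$ for $\nu\ge2$ and $\epsilon\le1/2$.

We have not tried to optimize the constant $10^8$, and for moderate $\nu$ the explicit bounds of~\cite{Saun25} remain smaller. We do not know whether the constant $4$, valid for pairwise self-concordant barriers, holds in general. Each step of our construction solves the conic program~\eqref{eq.program} with a random objective and makes no reference to the barrier. We have not analyzed the cost of carrying out these steps in finite precision.

\end{document}
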